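\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newenvironment{pr}[1]{\begin{proof}[\bf Proof of #1]}{\end{proof}}
\newcommand{\R}{\mathbb R}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\dl}{\,\frac{\mathrm dr}{r}}
\newcommand{\A}{\mathcal A}
\renewcommand{\L}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Infinite-time blowup with supercritical mass]
{Infinite-time blowup for the fully parabolic Keller--Segel system with supercritical mass on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
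We classify the radial solutions with mass $M>8\pi$ of the fully parabolic Keller--Segel system with degradation on the plane. Such a solution blows up in finite time, or behaves like the heat kernel, or exists globally and splits into a concentrating bubble of mass $8\pi$ and a Gaussian of mass $M-8\pi$. In the last case its maximum grows linearly in time, with an explicit constant that depends only on $M$ and the degradation rate. The first two behaviors are stable, and the third occurs on every path of initial data joining them. Blowup in infinite time therefore takes place for every supercritical mass. No moment assumption is needed.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{KS}
\left\{
\begin{aligned}
&\partial_tu=\Delta u-\nabla\cdot(u\nabla v),&t>0,\ &x\in\R^2,\\
&\partial_tv=\Delta v-\lambda v+u,&t>0,\ &x\in\R^2,\\
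&(u,v)(0,x)=(u_0,v_0)(x),&&x\in\R^2,
\end{aligned}\right.
\end{equation}
where $\lambda>0$ and $u_0,v_0\ge0$. In the model of Keller and Segel \cite{KS}, $u$ is the density of a population of cells. The cells produce a chemical of concentration $v$, which attracts them and decays at the rate $\lambda$. The mass $M=\|u_0\|_1$ is conserved. A special role is played by the value $8\pi$, the common mass of the bubbles
\[
U_\ell(x)=\frac{8\ell^2}{(\ell^2+|x|^2)^2},\qquad \ell>0 .
\]
Our aim is to determine what radial solutions do when $M>8\pi$.

The picture is clearest for the parabolic-elliptic system without degradation, in which the second equation is replaced by $0=\Delta v+u$. There solutions are global if $M\le8\pi$ and blow up in finite time if $M>8\pi$ \cite{Wei}. Blowup in infinite time is confined to the mass $8\pi$ \cite{BCM,BC1,DPDMW}, and the radial dynamics were recently classified by Buseghin and Collot \cite{BC2}.

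For the fully parabolic system the situation is as follows.
\begin{enumerate}
\item[(a)] Solutions with $M<8\pi$ are global \cite{CC,Mi13}, and the radial ones are bounded \cite{H2}. Hosono \cite{H1} proved global existence for $M=8\pi$ without symmetry or moment assumptions.
\item[(b)] For $M>8\pi$ there are radial solutions, in a disc or on the plane, that blow up in finite time \cite{HV,Mi20a,Mi20b,Sch}.
\item[(c)] The mass does not decide the outcome. For $\lambda=0$ and a slowly relaxing chemical there are self-similar solutions with $M>8\pi$ \cite{BCD}. For $\lambda>0$, widely spread data of any mass lead to decay; see Lemma~\ref{lem:decay}.
\end{enumerate}
Thus blowup and decay coexist above $8\pi$. One would like to know which other global solutions exist, and what separates the two regimes. In a disc, Mizoguchi and Winkler announced that radial global solutions are bounded \cite{MW}. We show that on the plane this fails for every $M>8\pi$, and we describe all the unbounded radial global solutions. We use the class of data of \cite{H1}, restricted to radial functions.

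\begin{defn}
Let $X$ be the set of radial pairs $(u_0,v_0)\in L^1(\R^2)\times(L^1\cap H^1)(\R^2)$ with $u_0,v_0\ge0$ and $u_0,v_0\not\equiv0$, with the topology of this product. Let $X_M$ consist of the pairs with $\|u_0\|_1=M$. By a solution we mean the maximal mild solution, and $T\in(0,\infty]$ is its existence time.
\end{defn}

We write $G_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$, and $\gamma$ denotes Euler's constant.

\begin{thm}\label{thm1}
Let $\lambda>0$, $M>8\pi$ and $(u_0,v_0)\in X_M$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] {\rm(Blowup in finite time)} $T<\infty$.
\item[(ii)] {\rm(Decay)} $T=\infty$, and $\|u(t)-MG_t\|_1+t\|u(t)-MG_t\|_\infty\to0$ as $t\to\infty$.
\item[(iii)] {\rm(Blowup in infinite time)} $T=\infty$, and as $t\to\infty$
\[
\|u(t)-U_{\ell(t)}-(M-8\pi)G_t\|_1+\frac1t\|u(t)-U_{\ell(t)}\|_\infty\to0,
\qquad \ell(t)^2=\frac{M-8\pi}{2\pi e^{4\gamma}\lambda^2t}.
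\]
In particular,
\begin{equation}\label{rate}
\lim_{t\to\infty}\frac{\|u(t)\|_\infty}{t}=\frac{16\pi e^{4\gamma}\lambda^2}{M-8\pi}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{thm2}
Let $\lambda>0$ and $M>8\pi$. The data leading to {\rm(i)} and the data leading to {\rm(ii)} form two nonempty open subsets of $X_M$. Every continuous path in $X_M$ from one of them to the other contains data leading to {\rm(iii)}. In particular, {\rm(iii)} occurs for some smooth and compactly supported data of mass $M$.
\end{thm}

\begin{rem}
The law \eqref{rate} expresses an equilibrium between the bubble and the cells around it. The Gaussian has density $\rho=(M-8\pi)/(4\pi t)$ near the origin, and we prove that $u\approx\rho e^v$ there. A bubble satisfies this relation only if $\ell^2=2e^{-4\gamma}\lambda^{-2}\rho$. So the bubble shrinks because its surroundings spread out.
\end{rem}

\begin{rem}
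Radial symmetry is used throughout, and the classification of nonradial solutions is not addressed. Nor do we prove that the data in {\rm(iii)} form a hypersurface.
\end{rem}

Threshold solutions are classically found by a connectedness argument, as in \cite{NST}. The difficulty is that a limit of global solutions might blow up in finite time. The system has no comparison principle, and the Lyapunov functional need not diverge at a blowup of mass $8\pi$. One must therefore exclude that nearby solutions almost collapse and then spread again. We do this with the second moment of the innermost part of the mass. The term $\partial_tv$ produces an error of no definite sign in its evolution, and we show by means of a modified Lyapunov functional that this error is negligible. For \eqref{rate} we compute the localized Lyapunov functional of nearly stationary states with an error much smaller than $1/t$. This gives an inequality of {\L}ojasiewicz type, which rules out even brief departures from equilibrium.

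Several ingredients are borrowed. The separation into exterior and interior estimates and the use of cut-off Lyapunov functionals follow \cite{H1}. Bounding the functional from below by its dissipation is the idea of Winkler \cite{Win} and Mizoguchi--Winkler \cite{MW}. The partial mass goes back to \cite{JL}, and regularity under small local mass to \cite{NSS}. Lemma~\ref{lem:poho} contains radial forms of the Pohozaev identity and of the logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL}.

Section~\ref{sec:pre} collects preliminary estimates, and Section~\ref{sec:lyap} introduces the localized Lyapunov functional. In Section~\ref{sec:stab} we prove that blowup in finite time is stable. Section~\ref{sec:large} treats global solutions that do not decay. The theorems are proved in Section~\ref{sec:main}.

\section{Preliminary}\label{sec:pre}
Replacing $(u,v)$ by $(\lambda^{-1}u,v)(t/\lambda,x/\sqrt\lambda)$, we assume from now on that $\lambda=1$. Radial functions are identified with functions of $r=|x|$. We fix a smooth nonincreasing $\phi$ with $\phi=1$ on $[0,1]$, $\phi=0$ on $[2,\infty)$ and $\phi_r^2\le C\phi$, and put $\phi_R(r)=\phi(r/R)$.

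The local theory is contained in \cite[Proposition 3.1 and Lemma 3.3]{H1}, combined with parabolic smoothing.

\begin{prop}\label{prop:loc}
For data in $X$ the solution exists and is unique. It is radial, conserves the mass of $u$, and is smooth and positive for $0<t<T$. If $T<\infty$, then $\|u(t)\|_\infty$ is unbounded as $t\to T$. If the data converge in $X$, then $\liminf T_k\ge T$. In that case the solutions converge in $L^1\times H^1$, and with all derivatives in $L^\infty$, locally uniformly in $t\in(0,T)$.
\end{prop}

We also use the local theory of the equation $\partial_tu=\Delta u-\nabla\cdot(ub)$ \cite{AS,LSU}. Consider a nonnegative solution in a cylinder of radius $d$ and length $d^2$, and suppose that $\sup_t\|b\|_{L^4}\le Cd^{-1/2}$ there. Then the H\"older and Harnack estimates hold at the scale $d$, and $u\le Cd^{-2}\sup_t\|u\|_{L^1}$ in the half cylinder. We call the last bound the local maximum principle. If the cylinder is cut off at $t=0$, the supremum of the initial value has to be added.

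\begin{lem}\label{lem:decay}
Let $Y(t)=\|u(t)\|_2^2+\|\nabla v(t)\|_2^2$. There is an absolute constant $\ep_*>0$ such that, if $Y(t_0)<\ep_*$ for some $t_0\in(0,T)$, then Theorem~{\rm\ref{thm1}(ii)} holds.
\end{lem}
\begin{pr}{Lemma \ref{lem:decay}}
By the inequality $\|f\|_4^2\le C\|f\|_2\|\nabla f\|_2$,
\begin{align*}
\tfrac12Y'+\|\nabla u\|_2^2+\|\Delta v\|_2^2+\|\nabla v\|_2^2&=\int(1+u)\nabla u\cdot\nabla v\d x\\
&\le\tfrac12\|\nabla u\|_2^2+\tfrac12\|\nabla v\|_2^2+CY^{1/2}\big(\|\nabla u\|_2^2+\|\Delta v\|_2^2\big).
\end{align*}
For small $\ep_*$ the function $Y$ decreases after $t_0$, and Nash's inequality gives $Y'\le-cY^2$. Hence $Y\le C/t$. Duhamel's formula for $v$ yields $\|\nabla v\|_4\le Ct^{-1/2}$, and the local maximum principle yields $\|u\|_\infty\le C/t$. Thus $T=\infty$ and $\|\nabla v\|_\infty\le C/t$. The Duhamel term in the equation for $u$ is therefore $O(t^{-1/2}\ln t)$ in $L^1$ and $O(t^{-3/2}\ln t)$ in $L^\infty$. The assertion follows from the asymptotics of $G_t*u_0$.
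\end{pr}

From now on the data are smooth and satisfy
\begin{equation}\label{H}
\|u_0\|_1+\|v_0\|_1\le A,\qquad u_0+|\nabla v_0|^2\le A(1+|x|^{-2}).
\end{equation}
For a given solution this is achieved by a shift of time. The constants in the rest of this section depend only on $A$.

\begin{lem}\label{lem:apriori}
Let $d=\min\{|x|,\sqrt{1+t}\}$. For $0\le t<T$,
\[
u\le Cd^{-2},\qquad v\le C\ln(1+d^{-2}),\qquad|\nabla v|\le Cd^{-1}(1+d)^{-2}.
\]
If $t\ge d^2/2$, then $|\partial_t^j\nabla^iu|+d^{-1}|\partial_t^j\nabla^{i+1}v|\le C_{i,j}d^{-2-i-2j}$ for all $i,j\ge0$.
\end{lem}
\begin{pr}{Lemma \ref{lem:apriori}}
We start from $v(t)=e^{-t}G_t*v_0+\int_0^te^{-s}G_s*u(t-s)\d s$. The first term obeys the stated bounds. Averaging over circles, we have for radial $u$
\[
(|\nabla G_s|*u)(y)\le C\min\{s^{-1}|y|^{-1},s^{-3/2}\},\qquad\big\||\nabla G_s|*u\big\|_1\le Cs^{-1/2}.
\]
So the norm of $\nabla G_s*u$ in $L^4(B_{d/2}(x))$ is at most $Cs^{-7/8}d^{-3/4}$, and also at most $Cs^{-3/2}d^{1/2}$. We use the first bound for $s\le d^2$ and the second for $s\ge d^2$, and obtain $\|\nabla v\|_{L^4(B_{d/2}(x))}\le Cd^{-1/2}$. The local maximum principle gives $u\le Cd^{-2}$.

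Inserting this in Duhamel's formula, we get $|\nabla v|\le C/d$. For $d\ge1$ the factor $e^{-s}$ gives $v+|\nabla v|\le Cd^{-2}$. The bound on $v$ for $d\le1$ follows by integration in $r$. Interior estimates, applied to the two equations in turn, give the bounds on the derivatives. Finally, $|\nabla u|\le Cd^{-3}$ and Duhamel's formula imply $|\nabla v|\le Cd^{-3}$ for $d\ge1$.
\end{pr}

We shall work with the radial quantities
\begin{gather*}
m=\int_0^ru\,s\d s,\qquad n=-rv_r,\qquad q=m-n,\qquad p=r^2u=rm_r,\qquad w=\ln u-v,\\
D(t,r)=\int_0^r(uw_s^2+v_t^2)\,s\d s .
\end{gather*}
The time variable is often omitted, and $\mathrm dm=ur\d r$. The mass $8\pi$ corresponds to $m=4$. With $\A=\partial_r^2-r^{-1}\partial_r$, the system gives
\begin{equation}\label{mq}
m_t=ruw_r=\A m+nu,\qquad q=\int_0^r(v_t+v)\,s\d s,\qquad q_t=\A q+m_t+n.
\end{equation}
If $f=r^2\psi$ and $\psi$ is regarded as a radial function on $\R^4$, then $\A f=r^2\Delta\psi$. Moreover $\int f^2\dl$ and $\int f_r^2\dl$ are constant multiples of $\|\psi\|_{L^2(\R^4)}^2$ and $\|\nabla\psi\|_{L^2(\R^4)}^2$. We also note that, for smooth $\varphi$ supported in $B_K$,
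\begin{equation}\label{move}
\Big|\frac{\mathrm d}{\mathrm dt}\int u\,\varphi(x/r)\d x\Big|\le C_\varphi\,r^{-1}D(t,Kr)^{1/2}.
\end{equation}

\begin{lem}\label{lem:eps}
There is $\ep_0>0$ with the following property. Let $0<r\le1$ and $r^2\le t_1\le T$. Suppose that $m(t,r)\le\ep_0$ for $t_1-r^2<t<t_1$ and $\int_{t_1-r^2}^{t_1}D(t,r)\d t\le1$. Then $u+|\nabla v|^2\le Cr^{-2}$ in $(t_1-r^2/8,t_1)\times B_r$.
\end{lem}
\begin{pr}{Lemma \ref{lem:eps}}
Rescale to $r=1$, and put $f=u\phi_{1/2}$. By Lemma~\ref{lem:apriori}, $u$ and $\nabla v$ are bounded outside $B_{1/2}$. Since $-\Delta v\le u-v_t$,
\[
\frac{\mathrm d}{\mathrm dt}\|f\|_2^2+2\|\nabla f\|_2^2\le\|f\|_3^3+CD^{1/2}\|f\|_4^2+C
\le(C\ep_0+\tfrac12)\|\nabla f\|_2^2+CD\|f\|_2^2+C.
\]
For small $\ep_0$, Nash's inequality shows that $y=\|f\|_2^2$ satisfies $y'+cy^2\le CDy+C$. Hence $y\le C$ on the second half of the interval. Duhamel's formula then bounds $\nabla v$ in $L^4(B_1)$. The local maximum principle bounds $u$, and Duhamel's formula bounds $\nabla v$.
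\end{pr}

The partial mass of the bubble is $m_\ell=4r^2/(\ell^2+r^2)$. It satisfies $r\partial_rm_\ell=B(m_\ell)$, where $B(a)=a(4-a)/2$. We define
\[
P=p-B(m),\qquad E(r)=\int_0^r\big(p\ln p+B(m)\big)\frac{\mathrm ds}s,\qquad e(a)=a+\int_0^a\ln|B(b)|\d b .
\]

\begin{lem}\label{lem:poho}
At each time, the following hold for $0<r\le1$.
\begin{enumerate}
\item[(i)] We have $P(r)=\int_0^r(q+sw_s)\d m$, and
\[
|P(r)|\le C\Big(D(r)\int_0^rs^2\d m\Big)^{1/2}+C\int_0^rs^2\ln\frac2s\d m\le Cr\big(1+D(r)^{1/2}\big).
\]
\item[(ii)] Let $m(\ell)=2$ with $\ell\le1$. Then $|m-m_\ell|\le2\int_0^1|P|\dl$. If $|P|\le\kappa r$ on $(0,1]$, then $|m-m_\ell|\le\kappa r$ for $r\ge\ell$, and $|m-m_\ell|\le2\kappa r\ln(\ell/r)$ for $r\le\ell$.
\item[(iii)] If $|P|\le\bar P$ on $(0,r)$, then
\[
-2\int_0^r|P|\frac{\mathrm ds}s\le E(r)-e(m(r))\le\int_0^r|P|\frac{\mathrm ds}s+C\bar P\ln(2+1/\bar P).
\]
If $m(r)<4$, then $0\le E(r)-e(m(r))\le\int_0^rP^2B(m)^{-1}\frac{\mathrm ds}s$.
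\end{enumerate}
\end{lem}
\begin{pr}{Lemma \ref{lem:poho}}
(i) From $u_r=u(w_r+v_r)$ we get $p_r=(2-m+q+rw_r)m_r$, which gives the formula. By \eqref{mq} and Lemma~\ref{lem:apriori}, $|q(s)|\le sD(s)^{1/2}+Cs^2\ln(2/s)$. Now use the Cauchy--Schwarz inequality.

(ii) The function $h=m-m_\ell$ solves $rh_r=(2-\frac12(m+m_\ell))h+P$ with $h(\ell)=0$. For $r\ge\ell$ the coefficient is nonpositive, so $|h(r)|\le\int_\ell^r|P|\d s/s$. For $r\le\ell$ it is at least $1-m_\ell/2$, so $|h(r)|\le2\int_r^\ell(r/s)|P|\d s/s$.

(iii) The upper bound follows from $E=\int\ln p\d m+m-\int P\d s/s$ and $p\le|B(m)|+\bar P$. For the lower bound we use
\begin{equation}\label{conv}
p\ln p\ge p\ln b+p-b\qquad(b>0)
\end{equation}
with $b=|B(m)|$, together with $B(m)-|B(m)|\ge-2|P|$. If $m(r)<4$, then $E-e(m)=\int(p\ln(p/B)-p+B)\d s/s$, and $0\le x\ln x-x+1\le(x-1)^2$.
\end{pr}

\section{Localized Lyapunov functional}\label{sec:lyap}
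For $R\ge1$ and $\rho>0$ we set
\[
\L_{R,\rho}(t)=\int_0^\infty\phi_R\Big(u\ln\frac u\rho-u+\rho-uv+\frac12v_r^2+\frac12v^2\Big)r\d r .
\]
Its derivative is $-\int\phi_R(uw_r^2+v_t^2)r\d r-\int\partial_r\phi_R\,((w-\ln\rho)uw_r+v_rv_t)r\d r$. Hence
\begin{equation}\label{dL}
\frac{\mathrm d}{\mathrm dt}\L_{R,\rho}\le-\frac12D(t,R)+\frac C{R^2}\int_R^{2R}\big(u(w-\ln\rho)^2+v_r^2\big)r\d r .
\end{equation}

\begin{prop}\label{prop:lyap}
Suppose that $T=\infty$. There is $K=K(A)$ such that
\[
\L_{1,1}(t)\ge-K,\qquad\int_0^tD(s,1)\d s\le2\L_{1,1}(0)+2K(1+t)\qquad(t\ge0).
\]
For large $\tau$, with a constant depending on the solution,
\begin{equation}\label{logD}
\int_\tau^{4\tau}D(t,\sqrt t/2)\d t\le C\ln\tau .
\end{equation}
Moreover $|\L_{R,\rho}(t)|\le C\ln\tau$ if $\tau/2\le t\le2\tau$, $1\le R\le\sqrt\tau$ and $\rho$ is comparable to $1/\tau$.
\end{prop}
\begin{pr}{Proposition \ref{prop:lyap}}
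Integration by parts gives
\begin{equation}\label{LE}
\int_0^1\Big(u\ln u-uv+\frac12v_r^2\Big)r\d r=E(1)+\frac12\int_0^1q^2\dl-m(1)v(1).
\end{equation}
By Lemmas~\ref{lem:apriori} and~\ref{lem:poho}, $y=-\L_{1,1}$ satisfies $y\le C(1+D(t,1)^{1/2})$. By \eqref{dL}, $y'\ge\frac12D(t,1)-C$. So $y'\ge cy^2$ as soon as $y$ exceeds a constant depending on $A$, and this is impossible for a global solution. The first two claims follow.

For $t\ge R^2/2$ and $\rho=R^{-2}$, Lemma~\ref{lem:apriori} bounds the last term of \eqref{dL} by $CR^{-2}$. It also gives $\L_{2R,(2R)^{-2}}(2R^2)\le\L_{R,R^{-2}}(2R^2)+C$. By induction, $\L_{R,R^{-2}}(t)\le C\ln(2R)$ for $R^2/2\le t\le4R^2$. For $r\ge1$ the bracket in $\L_{R,\rho}$ is at least $-Cu$, so that $\L_{1,\rho}-C\le\L_{R,\rho}\le\L_{\sqrt\tau,\rho}+C$. Replacing $\rho$ by $\rho'$ changes $\L_{R,\rho}$ by at most $C|\ln(\rho/\rho')|+CR^2|\rho-\rho'|$. This proves the last claim, and \eqref{logD} follows by integrating \eqref{dL} with $R=\sqrt\tau$ and $\rho=1/\tau$.
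\end{pr}

\section{Stability of blowup in finite time}\label{sec:stab}
The goal of this section is the following statement.

\begin{prop}\label{prop:closed}
Let $(u_k,v_k)$ be global solutions whose data converge in $X$ to the data of $(u,v)$. Then $(u,v)$ is global.
\end{prop}

We argue by contradiction and suppose that $T<\infty$. In Subsection~\ref{sub:limit} we extend $(u,v)$ beyond $T$ and measure its distance from a Dirac mass. In Subsection~\ref{sub:mod} we estimate the effect of $\partial_tv$ in terms of this distance. In Subsection~\ref{sub:vir} we show that the distance is negligible compared with itself.

\subsection{The limit solution}\label{sub:limit}
After a shift of time, all $(u_k,v_k)$ satisfy \eqref{H} with the same $A$, and their values of $\L_{1,1}(0)$ are bounded. By Proposition~\ref{prop:lyap}, the functions $D_k(t,1)$ are bounded in $L^1(0,T+1)$. Along a subsequence they converge weakly to a finite measure $\nu$. By Lemma~\ref{lem:apriori} we may also assume that $u_k,v_k,m_k$ converge with all derivatives, locally uniformly in $\{0<t<T+1,\ r>0\}$. The limit extends $(u,v,m)$ beyond $T$ away from the origin, and we denote it by the same letters. For $a\ge4$ and small $r$, put
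\[
\Phi_a(t)=\int_0^1(a-m)_+\,r\d r,\qquad
\omega(r)=\sup_{T\le t\le T+r^2}\Big[(m(t,r)-4)_++\frac{\Phi_4(t)}{r^2}\Big].
\]
For a smooth solution with $m(1)>a$, let $r_a$ be defined by $m(r_a)=a$. Then $2\Phi_a=\int_0^{r_a}r^2\d m$. By \eqref{mq} and Lemma~\ref{lem:poho}(i),
\begin{equation}\label{vir}
\Phi_a'=B(a)-p(r_a)+\int_0^{r_a}q\d m\le-2(a-4)+\int_0^{r_a}q\d m .
\end{equation}

\begin{lem}\label{lem:limit}
The limit has the following properties.
\begin{enumerate}
\item[(i)] As $(t,r)\to(T,0)$, we have $\int_0^rq^2\d s/s+|q|+r|q_r|\to0$.
\item[(ii)] $m(T,0+)=4$. There are $t_j\uparrow T$ such that, with $r_j=\sqrt{T-t_j}$, we have $m(t_j,r_j)\to4$ and $E(t_j,r_j)\to e(4)$.
\item[(iii)] $\omega(r)\to0$ as $r\to0$, and $\omega(r)\ge m(T,r)-4\ge cr^N$ for some $c,N>0$ and all small $r$.
\end{enumerate}
\end{lem}
\begin{pr}{Lemma \ref{lem:limit}}
(i) By \eqref{mq}, the functions $\psi_k=\phi_{1/2}q_k/r^2$ are bounded in $L^2(0,T+1;H^1(\R^4))$. Since $u_k\le Cr^{-2}$, Hardy's inequality gives
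\[
\Big|\int_0^1\partial_tm_k\,\varphi\,r\d r\Big|\le D_k^{1/2}\Big(\int_0^1u_k\varphi^2r^3\d r\Big)^{1/2}\le CD_k^{1/2}\|\nabla\varphi\|_{L^2(\R^4)}.
\]
Hence $\partial_t\psi_k$ is bounded in $L^2(0,T+1;H^{-1}(\R^4))$. Both bounds pass to the limit, which is therefore continuous in time with values in $L^2(\R^4)$. This proves the claim for the integral. The other two follow by interpolation, because $r^i\partial_r^iq$ is bounded for each $i$.

(ii) Since $\int_0^TD(t,1)\d t<\infty$, there are $t_j\uparrow T$ with $r_j^2D(t_j,1)\to0$. Let $m_0=m(T,0+)$. By \eqref{move}, the densities $r^2u(t,r\,\cdot)$ converge weakly to $2\pi m_0\delta_0$ as $r\to0$, uniformly for $T-r^2\le t<T$. By the derivative bounds, $m(t,r)\to m_0$ and $p(t,r)\to0$ in this range. Lemma~\ref{lem:poho}(i) at $(t_j,r_j)$ gives $B(m_0)=0$. If $m_0=0$, then Lemmas~\ref{lem:eps} and~\ref{lem:apriori} show that $u$ is bounded up to time $T$, which is false. So $m_0=4$, and Lemma~\ref{lem:poho}(iii) gives the limit of $E$.

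(iii) Harnack's inequality gives $u(T-r^2/4,r/2)\ge cu(T-r^2,r)$, and $u(T,s)\ge cu(T-r^2,r)$ for $r/2\le s\le r$. Iteration yields a polynomial lower bound for $u(T,r)$, and thus for $m(T,r)-4$. In particular, $m_k(t,1)-4$ is bounded below by a positive constant for $t$ near $T$ and large $k$.

For $u_k$ we have $\int_0^{r_4}q\d m=\int_0^1(4-m)_+q_r\d r\le C\Phi_4^{1/2}(1+D_k^{1/2})$. Insert this in \eqref{vir} and let $k\to\infty$. Since $\Phi_4$ is continuous and $\Phi_4(T)=0$, we find
\[
\Phi_4(T+s)\le Cs\big(s+\nu((T,T+s])\big)=o(s).
\]
Finally, $|m_t|\le Cr^{-2}$ gives $m(t,r)\le m(t,Kr)\le m(T,Kr)+CK^{-2}$ for $T\le t\le T+r^2$ and $K\ge1$. Let $r\to0$ and then $K\to\infty$.
\end{pr}

Let $\bar\omega(r)=\sup_{s\le r}\omega(s)$. By the polynomial lower bound, there are arbitrarily small $r$ with $\bar\omega(8r)\le C\bar\omega(r)$. For each of them choose $R\le r$ with $\omega(R)\ge\bar\omega(r)/2$. This gives a sequence $R\to0$ such that
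\begin{equation}\label{double}
\delta:=\bar\omega(8R)\le C\omega(R),\qquad cR^N\le\delta\to0 .
\end{equation}

We now replace $(t,r)$ by $(T+R^2t,Rr)$. The quantities $m,n,p,q,P,E$ are invariant, $D$ is multiplied by $R^2$, and $\Phi_a$ becomes $\int_0^{1/R}(a-m)_+r\d r$. In \eqref{mq}, the terms $v$ and $n$ in the two formulas for $q$ acquire a factor $R^2$. In the new variables,
\begin{equation}\label{b1}
m\le4+\delta\quad\text{and}\quad\Phi_4(t)\le\delta t\qquad(r\le8,\ 0\le t\le64).
\end{equation}
Since $(4-m(r))_+\le2\Phi_4/r^2$, it follows that $m(5r^2,2r)-m(5r^2,r)\le C\delta$ for $r\le3$. By Harnack's inequality, $p\le C\delta$ for $r\le3$ and $|t|\le4r^2$. With the interior gradient estimate and \eqref{b1}, we obtain for $r\le2$
\begin{equation}\label{b2}
p+r^2|m_t|\le C\delta\quad(|t|\le2r^2),\qquad\int_0^rs^2\d m\le C\delta r^2\quad(0\le t\le2r^2).
\end{equation}

\subsection{Modified Lyapunov functional}\label{sub:mod}
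For each $j$ we choose $k=k(j)\ge j$ so large that $(u_k,v_k)$ is as close to $(u,v)$ at the time $t_j$ as is needed below. The letters $m,p,q,\dots$ now refer to this smooth solution. We write $o(1)$ for a quantity whose upper limit as $j\to\infty$ tends to zero as $R\to0$. Let $t'\in(0,1]$ be arbitrary. For large $j$, the bounds \eqref{b1} and \eqref{b2} remain true with larger constants for $t\ge t'$, and also for $1\le r\le2$ and $t_j\le t\le2$. No constant below depends on $t'$.

By Lemma~\ref{lem:poho}(i), $|P|\le\kappa r$ for $r\le1/R$, where $\kappa(t)=C(R+D(t,1/R)^{1/2})$. Since $\nu((T,T+2R^2])\to0$,
\begin{equation}\label{kap}
\int_{t'}^2\kappa^2\d t=o(1).
\end{equation}
Define
\[
\F(t)=\int_0^\infty\phi\Big(p\ln\frac p\delta-p+B(m)\Big)\dl+4(1+\ln\delta)-e(4).
\]
We next separate the part of $q$ that is generated near the origin after the time $t_j$.

\begin{lem}\label{lem:q1}
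There is a function $q_1$ with $q_1(t,0)=0$ such that, with $g(t)^2=\int_0^\infty(\partial_rq_1)^2\dl$ and $\G(t)=\int_{t_j}^tg^2\d s$, we have for $t'\le t\le2$ and large $j$
\begin{gather}
|q-q_1|\le o(1)\Big(\frac{r^2}{t+r^2}+r^2+\delta r\Big)\quad(r\le1/R),\qquad\int_{t'}^2g^2\d t=o(1),\label{q1a}\\
\G(t)\le C\delta-\F(t).\label{q1b}
\end{gather}
\end{lem}
\begin{pr}{Lemma \ref{lem:q1}}
By Lemma~\ref{lem:limit}(i) there is $r_0>0$, independent of $j$, with $\int_0^{r_0}q(t_j)^2\dl\le\delta$ for large $j$. Using the heat semigroup in $\R^4$, solve
\[
\partial_tq_2-\A q_2=f:=R^2\phi n-2\phi_rq_r-q\A\phi,\qquad q_2(t_j)=\mathbf 1_{\{r>r_0\}}\phi q(t_j).
\]
Put $q_1=\phi q-q_2$, so that $\partial_tq_1-\A q_1=\phi m_t$. Let $\psi$ solve the heat equation in $\R^4$ with $\psi(t_j)=q_2(t_j)/r^2$. Lemma~\ref{lem:limit}(i) gives
\[
\|\psi(t_j)\|_2=o(1),\qquad|\psi(t_j)|\le o(1)r^{-2},\qquad|f|\le CR^2\mathbf 1_{[0,2]}+o(1)\mathbf 1_{[1,2]}.
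\]
Therefore $|\psi|\le o(1)(t-t_j+r^2)^{-1}$ and $|q_2-r^2\psi|\le r^2(o(1)+CR^2\ln(2+1/r))$. We have $R^2\ln(1/\delta)\to0$ by \eqref{double}. Also $(1-\phi)|q|\le o(1)r^2$ for $r\le1/R$, because $q$ is bounded and tends to zero locally uniformly. Hence
\begin{equation}\label{qpsi}
|q-q_1-r^2\psi|\le o(1)(r^2+\delta r),
\end{equation}
which proves the first part of \eqref{q1a}. The energy estimate for $q_2$ and Hardy's inequality give $\iint(\partial_rq_2)^2\dl\d t=o(1)$. By \eqref{mq}, $\int(\phi q)_r^2\dl\le C\kappa^2$. The second part now follows from \eqref{kap}.

Since $p_t=r\partial_rm_t$ and $r\partial_r\ln p-B'(m)=m_t/u+q$, integration by parts gives
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\Big(\F+\frac12\int q_1^2\dl\Big)+g^2
&=-\int m_t\Big[\phi\Big(\frac{m_t}u+q-q_1\Big)+r\phi_r\ln\frac p\delta\Big]\dl\\
&\le\int_0^2\frac{(q-q_1)^2}{r^2}\d m+C\int_1^2p\Big(\ln\frac p\delta\Big)^2\d r\\
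&\le2\int_0^2\psi^2r^2\d m+C\delta .
\end{align*}
In the last step we used \eqref{b2} and \eqref{qpsi}. Since $|\psi|\le Cr_0^{-2}$, there is $t''>0$, independent of $j$, such that the integral of $\int_0^2\psi^2r^2\d m$ over $(t_j,t'')$ is at most $\delta$ for large $j$. For $t\ge t''$ we split at $r=\sqrt t$ and use \eqref{b2}:
\[
\int_0^2\psi^2r^2\d m\le C\delta\Big(t\|\psi(t)\|_\infty^2+\int\psi(t)^2r\d r\Big)
\le C\delta\Big(\big\|\nabla\psi\big(\tfrac{t+t_j}2\big)\big\|_2^2+\|\nabla\psi(t)\|_2^2\Big).
\]
Here we used the $L^4$--$L^\infty$ smoothing estimate and the inequalities of Sobolev and Hardy in $\R^4$. The time integral of the right-hand side is at most $C\delta\|\psi(t_j)\|_2^2\le C\delta$.

It remains to show that $\F(t_j)\le C\delta$. By the choice of $k(j)$, it suffices to do so for the limit solution. By Lemma~\ref{lem:limit}(ii), the integral over $(0,r_j)$ tends to $e(4)-4(1+\ln\delta)$. For $r_j\le r\le2$, \eqref{b2} and $m(0,r)\ge4$ give
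\[
p\ln\frac p\delta\le Cp,\qquad B(m)\le2(4-m)_+\le C\delta\frac{r_j^2}{r^2}.
\]
So this range contributes at most $C(m(t_j,2)-m(t_j,r_j))+C\delta\le C\delta$ for large $j$. This proves \eqref{q1b}.
\end{pr}

The next lemma is the key estimate. The obvious bounds for its left-hand side are no better than $O(\delta)$. The gain comes from the logarithmic divergence of the second moment of the bubble.

\begin{lem}\label{lem:key}
Let $\Lambda(t)^2=\int_0^{1/R}(4-m)_+^2\,r\d r$. Then $\int_{t'}^2\Lambda g\d t=o(1)\delta$.
\end{lem}
\begin{pr}{Lemma \ref{lem:key}}
Define $\ell(t)$ by $m(t,\ell)=2$, and put $\epsilon=\kappa\ell$. Since $\Phi_4\le C\delta$, we have $\ell^2+\Lambda^2\le C\delta$. At the times when $\epsilon\ge1$, therefore, $\Lambda g\le C\delta\kappa g$. These times contribute $o(1)\delta$ by \eqref{kap} and \eqref{q1a}. From now on let $\epsilon<1$.

By Lemma~\ref{lem:poho}(ii), for $\ell\le r\le\ell\epsilon^{-1/3}$ we have
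\[
\frac{\ell^2}{r^2}\le4-m\le4-m_\ell+\epsilon^{2/3}.
\]
This range lies within $(0,1/R)$, because $m(1/R)>4$. Since $m$ increases, $4-m\le2(4-m_\ell)+5\epsilon^{2/3}$ for all $r$. Consequently
\begin{equation}\label{Lam}
\Lambda\le C\ell+C\delta^{1/2}\epsilon^{1/3},\qquad\ell^2\ln(1/\epsilon)\le3\Phi_4\le C\delta .
\end{equation}
The times with $\ell\le\delta^2$ thus contribute at most $C\delta^{7/6}\int(1+\kappa^{1/3})g\d t=o(1)\delta$. Let $S$ be the set of the remaining times, at which $\epsilon<1$ and $\ell>\delta^2$.

We bound $\F$ from below on $S$. Write $m(1)=4+\mu$, so that $|\mu|\le C\delta$. The range $1\le r\le2$ contributes at least $-C\delta$. On $(0,1)$ we apply \eqref{conv} with $b=m(4+\mu-m)/2$, and obtain
\[
\F\ge-\mu\Big(\frac12\int_0^1m\dl+\ln\delta\Big)-C\delta .
\]
Lemma~\ref{lem:poho}(ii) gives $\int_0^\ell m\dl\le C$. Since $m\le4+C\delta$ and $\ell>\delta^2$, the bracket is at most $\ln(\delta/\ell^2)+C$. It is also at least $-C$, because $\int_{\sqrt\delta}^1(4-m)_+\dl\le\Phi_4/\delta\le C$. With \eqref{q1b} and $\ell^2\le C\delta$, we conclude that
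\begin{equation}\label{Gell}
\ell(t)^2\le C\delta\exp\Big(-\frac{\G(t)}{C\delta}\Big)\quad(t\in S),\qquad\int_Sg^2\d t\le C\delta\ln\frac1\delta .
\end{equation}
The second bound follows from the first, since $\ell>\delta^2$ on $S$.

As $\epsilon\le C\delta^{1/2}\kappa$, we get $\int_S\delta^{1/2}\epsilon^{1/3}g\d t\le C\delta^{7/6}|\ln\delta|^{1/2}$. It remains to estimate $\int_S\ell g\d t$. The set where $\epsilon\ge\delta^{1/4}$ has measure at most $C\delta^{1/2}$ by \eqref{kap}. It therefore contributes at most $C\delta^{5/4}|\ln\delta|^{1/2}$. On the rest $S'$ of $S$, the geometric mean of the bounds for $\ell^2$ in \eqref{Lam} and \eqref{Gell} gives
\[
\int_{S'}\ell^2g^2\d t\le\frac{C\delta}{|\ln\delta|^{1/2}}\int_0^\infty e^{-\G/(2C\delta)}\d\G\le\frac{C\delta^2}{|\ln\delta|^{1/2}}.
\]
The Cauchy--Schwarz inequality completes the proof.
\end{pr}

\subsection{The second moment}\label{sub:vir}
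\begin{pr}{Proposition \ref{prop:closed}}
Let $4\le a\le4+\delta$. Since $(a-m)_+\le(4-m)_++\min\{\delta,(a-m)_+\}$,
\[
\int_0^{r_a}q_1\d m=\int_0^{r_a}(a-m)\,\partial_rq_1\d r\le\big(\Lambda+(\delta\Phi_a)^{1/2}\big)g .
\]
Moreover $\int_0^{r_a}r^2(t+r^2)^{-1}\d m\le2\Phi_4/t+\delta\le C\delta$. Hence \eqref{vir} and \eqref{q1a} give
\[
\Phi_a'\le-2(a-4)+\Lambda g+(o(1)+g)(\delta+\Phi_a)\qquad(t'\le t\le2).
\]
We apply Gronwall's inequality and Lemma~\ref{lem:key}, and let $j\to\infty$. For the limit solution we find that, whenever $\Phi_a(t')\le C\delta$,
\begin{equation}\label{final}
\Phi_a(t)\le\Phi_a(t')-2(a-4)(t-t')+o(1)\delta\qquad(t'\le t\le2).
\end{equation}
Taking $a=4$ and $t'\to0$, we get $\Phi_4=o(1)\delta$ on $[0,2]$. Next let $t'\in(0,1]$ and suppose that $a:=m(t',1)>4$. Then $\Phi_a(t')\le\Phi_4(t')+(a-4)/2$. Since $\Phi_a(t'+1)\ge0$, \eqref{final} gives $a-4=o(1)\delta$. Altogether $\omega(R)=o(1)\delta$, which contradicts \eqref{double}.
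\end{pr}

\section{Global solutions that do not decay}\label{sec:large}
Throughout this section
\begin{equation}\label{nd}
M>8\pi,\qquad T=\infty,\qquad Y(t)\ge\ep_*\quad\text{for all }t>0,
\end{equation}
and constants may depend on the solution. The parameter $\tau$ is large, and $t\in[\tau/2,2\tau]$. We write $a\lessapprox b$, or $a=O^*(b)$, if $|a|\le C(\ln\tau)^Cb$. The function $z=ue^{-v}=e^w$ satisfies $2(\sqrt z)_r=e^{-v/2}\sqrt u\,w_r$. Hence
\begin{equation}\label{z}
\big|\sqrt{z(s)}-\sqrt{z(s')}\big|^2\le D(s')\int_s^{s'}e^{-v}\dl\le D(s')\ln\frac{s'}s\qquad(s<s').
\end{equation}
We first describe the solution near the origin in terms of its dissipation, and then the exterior region. The two descriptions are combined by means of $\L_{R,\rho}$.

\subsection{Estimates in interior domains}
\begin{lem}\label{lem:int}
Let $\tau^{1/4}\le R\le\sqrt\tau$, and suppose that $u(t,r)\le C/\tau$ for $r\ge R$. Put $D=D(t,R)$ and $\sigma=\tau^{-1}+D$. Then $u\lessapprox\sigma$ for $r\ge1$, and $|m-4|\lessapprox\sigma$ for $1\le r\le2$.

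If $\sigma\le(\ln\tau)^{-3}$, there is $\ell$ with $m(\ell)=2$ and $\ell^2\lessapprox\sigma$, and $z$ is comparable to $\ell^2$ at some point of $[\ell,2\ell]$. Moreover, on $(0,1]$,
\begin{gather}
v=-2\ln(\ell^2+r^2)+O(1),\qquad u\lessapprox\sigma r^{-4}\quad(r\ge\ell),\label{i1}\\
|m-m_\ell|+|P|+\int_0^1|P|\dl+\int_0^1r^2\ln\frac2r\d m\lessapprox\sigma .\label{i2}
\end{gather}
\end{lem}
\begin{pr}{Lemma \ref{lem:int}}
If $\sigma>(\ln\tau)^{-3}$, the claims follow from Lemma~\ref{lem:apriori}. So let $\sigma\le(\ln\tau)^{-3}$. By \eqref{z},
\begin{equation}\label{zup}
z\le C\sigma(\ln\tau+|\ln r|)\qquad(r\le R).
\end{equation}
Lemma~\ref{lem:apriori} then gives $u\le C\sigma\ln\tau$ for $r\ge1$, and $p\le C\sigma r^{-C_0}\ln\tau$ for $r\le1$ with some $C_0>0$. At $r_*=(\sigma\ln\tau)^{1/(2C_0)}$, the quantities $p(r_*)$, $P(r_*)$ and $m(1)-m(r_*)$ tend to zero as $\tau\to\infty$. So $m(r_*)$ and $m(1)$ are both close to $0$ or both close to $4$. Note also that $|P|+|q|\le Cr$ on $(0,1]$, and that
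\begin{equation}\label{vr}
v(r)=v(s')+\int_r^{s'}(m-q)\frac{\mathrm ds}s .
\end{equation}

Suppose that $m(1)\le1/4$. Then $e^v\le Cr^{-1/4}$ for $r\le1$, so that $\|u\|_2^2\le C\sigma\ln\tau$. Testing the second equation with $\phi_{R/2}^2v$ gives $\|\nabla v\|_{L^2(B_{R/2})}\le\|u\|_2+CD^{1/2}+C/R$. Outside $B_{R/2}$ we have $\int|\nabla v|^2\le CR^{-3}\|\nabla v\|_1\le CR^{-3}$. Thus $Y(t)<\ep_*$, contrary to \eqref{nd}.

Hence $m(\ell)=2$ for some $\ell<r_*$. Lemma~\ref{lem:poho}(ii) and \eqref{vr} give the formula for $v$ in \eqref{i1}. Since $m(2\ell)-m(\ell)=6/5+O(\ell)$ and $u=ze^v$, the function $z$ is comparable to $\ell^2$ at some point of $[\ell,2\ell]$. By \eqref{zup}, $\ell^2\lessapprox\sigma$. The first inequality in \eqref{z} now gives $z\le C\ell^2+CDr^4$ on $[\ell,1]$, that is, $u\le C\ell^2r^{-4}+CD$. This proves \eqref{i1} and the bound on the last integral in \eqref{i2}. Lemma~\ref{lem:poho}(i) gives $|P|\lessapprox\sigma$. Using $|P|\le Cr$ for $r\le1/\tau$, we get $\int_0^1|P|\dl\lessapprox\sigma$. Lemma~\ref{lem:poho}(ii) completes the proof of \eqref{i2}, which includes $|m(1)-4|\lessapprox\sigma$.
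\end{pr}

\subsection{Estimates in exterior domains}
Fix $\alpha=1/100$. For $R=\tau^{1/3}$ or $R=\tau^{1/4}$, let $J_R=\{t;\ |t-\tau|\le R^2\tau^\alpha\}$. We consider the following property of a number $\rho$, for all $t\in J_R$:
\begin{equation}\label{O}
\left\{
\begin{aligned}
&u\le C/\tau&&\text{for }r\ge R/2,\\
&|u/\rho-1|\le\eta,\quad v+|v_r|\le C/\tau&&\text{for }R\le r\le2R,
\end{aligned}\right.
\qquad\text{with }\eta\lessapprox R^2\tau^{\alpha-1}.
\end{equation}

\begin{lem}\label{lem:ext}
As $\tau\to\infty$, $\tau u(\tau,\sqrt\tau y)\to(M-8\pi)G_1(y)$ locally uniformly in $y\ne0$. There is $\rho=\rho(\tau)$, with $4\pi\tau\rho\to M-8\pi$, such that \eqref{O} holds for $R=\tau^{1/3}$. If, for all large $\tau$,
\begin{equation}\label{pass1}
\int_{\tau-\tau^{2/3}}^{\tau+\tau^{2/3}}D(t,\tau^{1/3})\d t\lessapprox\tau^{2\alpha-1},
\end{equation}
then \eqref{O} also holds for $R=\tau^{1/4}$.
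\end{lem}
\begin{pr}{Lemma \ref{lem:ext}}
By \eqref{mq}, the function $\psi=(1-\phi)(m-4)/r^2$ solves $\psi_t-\Delta\psi=f$ in $\R^4$, where
\[
r^2|f|\le C(u+|m-4|)\mathbf 1_{[1,2]}+|n|u\,\mathbf 1_{[1,\infty)}.
\]
Fix a large time $t_1$. At a time $s\ge t_1$ we use Lemma~\ref{lem:apriori}, and Lemma~\ref{lem:int} with the radius $\sqrt s/2$. With $\sigma(s)=s^{-1}+D(s,\sqrt s/2)$, we find for $s\le2\tau$
\[
|f|\lessapprox\sigma(s)(1+r)^{-4}\quad(r\le\sqrt s),\qquad|f|\le Cs^{-3/2}u/r\le Cs^{-3}\quad(r\ge\sqrt s).
\]

Let $\psi_0$ solve the heat equation with $\psi_0(t_1)=\psi(t_1)$. The function $r^2\psi(t_1)$ is bounded and tends to $M/2\pi-4$ at infinity. Hence
\[
\tau\psi_0(\tau,\sqrt\tau y)\to\Big(\frac M{2\pi}-4\Big)\frac{1-e^{-|y|^2/4}}{|y|^2},\qquad|\partial_t\psi_0|+|\nabla^2\psi_0|\le C\tau^{-2}.
\]
We set $\rho=2\psi_0(\tau,0)$, so that $4\pi\tau\rho\to M-8\pi$.

Next we estimate the Duhamel term for $2\le r\le C\sqrt\tau$. The part of $f$ in $r\ge\sqrt s$ contributes $O(\tau^{-2})$ from the times $s\ge\tau/4$. At a time $s\le\tau/4$ it contributes at most $C\tau^{-2}s^{-3/2}\int e^{-r^2/C\tau}ur^2\d r\le C(\tau s)^{-3/2}$. In $\R^4$, the heat evolution of $(1+r)^{-4}$ over a time $s'\le2\tau$ is $O^*((r^2+s')^{-2})$. Therefore, by \eqref{logD},
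\begin{equation}\label{duh}
|\psi-\psi_0|\lessapprox\tau^{-3/2}+\int_{t_1}^t\frac{\sigma(s)\d s}{(r^2+t-s)^2}\lessapprox\tau^{-3/2}+\frac1{\tau r^2}+\frac\beta{r^4},\qquad\beta=1.
\end{equation}
With the derivative bounds of Lemma~\ref{lem:apriori}, this proves the first claim.

The function $m-4-\rho r^2/2$ solves $(\partial_t-\A)(m-4-\rho r^2/2)=nu$, and $|n|\le Cr^{-2}$ in our range. The interior gradient estimate and \eqref{duh} give
\begin{equation}\label{urho}
|u-\rho|\le C\frac{r^2+|t-\tau|}{\tau^2}+O^*\Big(\tau^{-3/2}+\frac1{\tau r^2}+\frac\beta{r^4}\Big)+\frac C{r^2}\sup u .
\end{equation}
Here the supremum is taken over a backward cylinder of size comparable to $r$ around $(t,r)$. Let $R=\tau^{1/3}$. We first insert $u\le Cr^{-2}$, and obtain $u\le C/\tau$ for $r\ge R/8$. Inserting this bound in turn, we get the estimate for $u/\rho-1$ in \eqref{O}. The bound for $v$ and $v_r$ follows from Duhamel's formula, in which distances larger than $R/2$ and times earlier than $t-R$ contribute $O(e^{-cR})$.

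Now assume \eqref{pass1}. We have just shown that Lemma~\ref{lem:int} may be applied at the time $s$ with the radius $s^{1/3}/2$. We do so for $s\ge\tau/4$. For $r\le C\tau^{1/3}$, summation over time intervals of length $\tau^{2/3}$ gives \eqref{duh} and \eqref{urho} with $\beta=\tau^{2\alpha-1}$. The same argument then proves \eqref{O} for $R=\tau^{1/4}$.
\end{pr}

\subsection{Refined estimate of the Lyapunov functional}
Put $c_0=\ln2-\gamma$, and define $\ell_*$ by $8\ell_*^2=\rho e^{4c_0}$. Thus $\ell_*^2=2e^{-4\gamma}\rho$.

\begin{lem}\label{lem:loj}
Let $R=\tau^{1/3}$ or $R=\tau^{1/4}$, and assume \eqref{O}. There is a number $\L_*=O(\ln\tau)$, independent of $t$, such that for $t\in J_R$ and $D=D(t,R)$,
\begin{equation}\label{loj}
|\L_{R,\rho}(t)-\L_*|\lessapprox\tau^{-9/8}+\E,\qquad\E:=R^2(D+\rho\eta^2+\rho^2).
\end{equation}
If $D\le\tau^{-17/16}$, then $|m(t,r)-m_{\ell_*}(r)|\lessapprox\tau^{-1/32}$ for $r\le1$.
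\end{lem}
\begin{pr}{Lemma \ref{lem:loj}}
If $\sigma>(\ln\tau)^{-3}$, then \eqref{loj} follows from Proposition~\ref{prop:lyap}. So we may use all of Lemma~\ref{lem:int}. In Steps 1 and 2, either $r_1=1$, or $D\le\tau^{-17/16}$ and $r_1=\tau^{-1/16}$. In both cases $\ell\le r_1$, $r_1^{-6}\le R^2$ and $R^2\sigma^2\le C\E$.

\smallskip
\emph{Step 1: elimination of $v$.} The radial Green function of $1-\Delta$ is $\Gamma(r,s)=I_0(r\wedge s)K_0(r\vee s)$, where $I_0,K_0$ are the modified Bessel functions. For $r,s\le1$,
\[
\Gamma=-\ln(r\vee s)+c_0+k(r,s),\qquad|k|\le C(r\vee s)^2\ln\frac2{r\vee s}.
\]
Let $\hat v=\int_0^R\Gamma(\cdot,s)\d m(s)$ and $h=v-\hat v$. Then $(1-\Delta)h=-v_t$ in $B_R$, and $\hat v,\hat v_r,h,h_r$ are $O^*(\sigma)$ at $r=R$. The maximum principle and the energy estimate give
\[
|h|\lessapprox D^{1/2}+\sigma,\qquad\|h\|_{H^1(B_R)}^2\lessapprox D+R\sigma^2 .
\]
By \eqref{i1} and \eqref{i2}, $\int_0^{r_1}I_0\d m=4+O^*(\sigma r_1^{-2})$, and $u\lessapprox\sigma(1+r^{-4})$ for $r\ge r_1$. Hence
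\begin{equation}\label{vK}
v=4K_0+O^*(D^{1/2}+\sigma r_1^{-2})\qquad(r_1\le r\le R).
\end{equation}
The annulus $R\le r\le2R$ contributes $O(\E)$ to $\L_{R,\rho}$, by \eqref{O}. Substituting $v=\hat v+h$ in $B_R$, we obtain
\begin{equation}\label{Lell}
\L_{R,\rho}=\int_0^R\Big(u\ln\frac u\rho-u+\rho\Big)r\d r-\frac12\int_0^R\!\!\int_0^R\Gamma\d m\d m+O^*(\E).
\end{equation}

\emph{Step 2: splitting at $r_1$.} The double integral over $(r_1,R)^2$ is at most $\int_{r_1}^Ru^2r\d r\lessapprox\E$. The two mixed parts contribute $-4\int_{r_1}^RK_0\d m+O^*(\E)$ to \eqref{Lell}. With $\bar u=\rho e^{4K_0}$, the terms involving $r\ge r_1$ therefore add up to
\[
\int_{r_1}^R(\rho-\bar u)\,r\d r+\int_{r_1}^R\Big(u\ln\frac u{\bar u}-u+\bar u\Big)r\d r+O^*(\E).
\]
As $u/\bar u\le\tau^C$, the second integrand is $O^*((\sqrt u-\sqrt{\bar u})^2)$. Write
\[
\sqrt u-\sqrt{\bar u}=(\sqrt z-\sqrt\rho)e^{v/2}+\sqrt\rho\,(e^{v/2}-e^{2K_0}).
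\]
By \eqref{z} and \eqref{O}, $(\sqrt z-\sqrt\rho)^2\lessapprox D+\rho\eta^2+\rho^3$. By \eqref{i1}, $v-4K_0$ is bounded on $[r_1,R]$. Using \eqref{vK}, we see that the second integral is $O^*(\E)$.

On $(0,r_1)$ we integrate by parts, as for \eqref{LE}. With $a=m(r_1)$, the result is
\begin{equation}\label{split}
\L_{R,\rho}=F(a)+\big[E(r_1)-e(a)\big]-S[m]+c_\rho+O^*(\E),
\end{equation}
where
\begin{gather*}
F(a)=e(a)-a(1+\ln\rho+2\ln r_1)+\frac{a^2}2(\ln r_1-c_0),\qquad S[m]=\frac12\int_0^{r_1}\!\!\int_0^{r_1}k\d m\d m,\\
c_\rho=\frac{\rho r_1^2}2+\int_{r_1}^R(\rho-\bar u)\,r\d r=O(\rho r_1^{-2}).
\end{gather*}
Note that $F(4)$ does not depend on $r_1$. We define
\[
\L_*=F(m_{\ell_*}(r_1))-S[m_{\ell_*}]+c_\rho\qquad\text{with }r_1=\tau^{-1/16}.
\]
Then $|\L_*-F(4)|\lessapprox\tau^{-7/8}$.

\smallskip
\emph{Step 3: the case $D\ge\tau^{-5/4}$.} Take $r_1=1$. By \eqref{split}, \eqref{i2} and Lemma~\ref{lem:poho}(iii), $|\L_{R,\rho}-F(4)|\lessapprox\sigma+\E$. Since $\E\ge\tau^{-3/4}$, this implies \eqref{loj}.

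\smallskip
\emph{Step 4: the profile.} Let $D\le\tau^{-17/16}$, $r_1=\tau^{-1/16}$ and $\theta=(\tau D)^{1/2}+r_1^2$. By \eqref{z}, \eqref{O} and \eqref{i1}, we have $z=\rho(1+O^*(\theta))$ for $\min\{\ell,1/\tau\}\le r\le R$. In particular $\ell^2$ is comparable to $\rho$. From \eqref{vr} with $s'=r_1$, \eqref{vK}, \eqref{i2} and the bound $|q|\le rD^{1/2}+Cr^2\ln(2/r)$, we get
\[
v=-2\ln(\ell^2+r^2)+4c_0+O^*(r_1^2)\qquad(1/\tau\le r\le r_1).
\]
Thus $u=8\ell_*^2(\ell^2+r^2)^{-2}(1+O^*(\theta))$ in this range. Integrating over $[\ell,2\ell]$ and comparing with \eqref{i2}, we find
\begin{equation}\label{prof}
\ell=\ell_*(1+O^*(\theta)),\qquad u=U_{\ell_*}(1+O^*(\theta))\quad(1/\tau\le r\le r_1).
\end{equation}
Together with \eqref{i2}, this proves the last claim of the lemma.

\smallskip
\emph{Step 5: the case $D\le\tau^{-5/4}$.} Now $\theta\le2r_1^2$. We show that the terms in \eqref{split} differ from those in $\L_*$ by $O^*(\tau^{-1}r_1^2)=O^*(\tau^{-9/8})$.

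For $\ell\le r\le r_1$, \eqref{i2} gives $B(m)\ge4-m\ge\ell^2/r^2$ and $|P|\lessapprox1/\tau$. For $r\le\ell$ we have $B(m)\ge m$, and Lemma~\ref{lem:poho}(i) gives $P^2/m\le Cr^2D+Cr^4\ln^2(2/r)$. By Lemma~\ref{lem:poho}(iii), $|E(r_1)-e(a)|\lessapprox\tau^{-1}r_1^2$.

By \eqref{i2} and \eqref{prof}, $|a-m_{\ell_*}(r_1)|\lessapprox1/\tau$. For $b$ between these two values, $B(b)=8\ell_*^2r_1^{-2}(1+O^*(r_1^2))$. By the definition of $\ell_*$,
\[
F'(b)=\ln B(b)-\ln\rho-2\ln r_1+b(\ln r_1-c_0)=O^*(r_1^2).
\]
Hence $|F(a)-F(m_{\ell_*}(r_1))|\lessapprox\tau^{-1}r_1^2$.

Finally, $\iint|k|\d m\d m\lessapprox1/\tau$ and $m(1/\tau)\lessapprox1/\tau$ by \eqref{i2}, and the same bounds hold for $m_{\ell_*}$. So \eqref{prof} gives $|S[m]-S[m_{\ell_*}]|\lessapprox\tau^{-1}r_1^2$.
\end{pr}

\subsection{Asymptotic profile}
\begin{prop}\label{prop:asym}
Under \eqref{nd}, Theorem~{\rm\ref{thm1}(iii)} holds.
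\end{prop}
\begin{pr}{Proposition \ref{prop:asym}}
Assume \eqref{O} for one of the two values of $R$, and put $y=\L_{R,\rho}-\L_*$. By \eqref{dL} and \eqref{O},
\begin{equation}\label{yD}
y'\le-\tfrac12D(t,R)+C(\rho\eta^2+\rho^2)\qquad\text{on }J_R .
\end{equation}
Combining this with \eqref{loj}, we obtain
\[
y'\le-\frac{|y|-b}{\Theta},\qquad\text{where }\ 0<\Theta\lessapprox R^2,\quad0<b\lessapprox\tau^{-9/8}+R^6\tau^{2\alpha-3}.
\]
If $y>b+\tau^{-2}$ at a time with $|t-\tau|\le R^2$, then $y-b$ grows at the exponential rate $1/\Theta$ backward in time. If $y<-b-\tau^{-2}$ at such a time, then $-y-b$ grows at this rate forward in time. Both are impossible, because $|y|\le C\ln\tau$ on $J_R$ and the length of $J_R$ exceeds $\tau^{\alpha/2}\Theta$. Integrating \eqref{yD}, we conclude that
\[
\int_{\tau-R^2}^{\tau+R^2}D(t,R)\d t\lessapprox\tau^{-9/8}+R^6\tau^{2\alpha-3}.
\]
By Lemma~\ref{lem:ext} this applies with $R=\tau^{1/3}$, and gives \eqref{pass1}. It therefore applies with $R=\tau^{1/4}$ as well, and gives
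\begin{equation}\label{pass2}
\int_{\tau-2}^\tau D(t,\tau^{1/4})\d t\lessapprox\tau^{-9/8}.
\end{equation}

Choose a time in $[\tau-2,\tau-1]$ at which $D\le\tau^{-17/16}$. At this time $m-m_{\ell_*}$ is uniformly small on $(0,1]$, by Lemma~\ref{lem:loj}. By \eqref{move} and \eqref{pass2}, the integral $\int u\varphi(x/\ell_*)\d x$ varies by only $O^*(\tau^{1/2-9/16})$ during $[\tau-2,\tau]$. Hence $\ell_*^2u(t,\ell_*\,\cdot)$ converges weakly to $U_1$ as $\tau\to\infty$, uniformly for $t\in[\tau-1,\tau]$.

Lemma~\ref{lem:eps} now applies with $r=c\ell_*$ for a small fixed $c$. With Lemma~\ref{lem:apriori} and the H\"older estimate, it shows that the functions $\ell_*^2u(\tau,\ell_*y)$ are equicontinuous and bounded by $C(1+|y|)^{-2}+C\tau^{-2}$. So they converge to $U_1$ uniformly on $\R^2$. Since $\ell_*/\ell(\tau)\to1$, this is the assertion in $L^\infty$.

By Lemma~\ref{lem:ext}, we also have local convergence to $(M-8\pi)G_\tau$ at the scale $\sqrt\tau$. The two profiles live on separated scales, and together they carry the whole mass $M$. The assertion in $L^1$ follows from the conservation of mass.
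\end{pr}

\section{Proof of the main results}\label{sec:main}
\begin{pr}{Theorem \ref{thm1}}
The three alternatives exclude one another. Let $T=\infty$. If $Y(t)<\ep_*$ for some $t>0$, then (ii) holds by Lemma~\ref{lem:decay}. Otherwise (iii) holds by Proposition~\ref{prop:asym}. The shift of time used for \eqref{H} does not affect these statements. The formula for general $\lambda$ follows by scaling.
\end{pr}

\begin{pr}{Theorem \ref{thm2}}
By the preceding proof, (ii) holds if and only if $Y(t)<\ep_*$ for some $t\in(0,T)$. This condition is open by Proposition~\ref{prop:loc}. It is satisfied for the data $(MG_s,G_s)$ with large $s$.

The set of data leading to (i) is open by Proposition~\ref{prop:closed}. To see that it is not empty, take
\[
u_0=\frac M{8\pi}U_\ell,\qquad v_0=(1-\Delta)^{-1}u_0,\qquad0<\ell\le1 .
\]
Here $q=\int_0^rv_0s\d s$, so that $|n|\le M/2\pi$. Thus \eqref{H} holds with $A$ independent of $\ell$, and $0\le q\le Cr^2\ln(2/r)$ for $r\le1$. By \eqref{LE},
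\[
\L_{1,1}(0)=E(1)+O(1)=B\Big(\frac M{2\pi}\Big)\ln\frac1\ell+O(1).
\]
Since $M>8\pi$, this tends to $-\infty$ as $\ell\to0$. By Proposition~\ref{prop:lyap}, $T<\infty$ for small $\ell$.

A path joining two disjoint open sets cannot be contained in their union. By Theorem~\ref{thm1}, it therefore contains data leading to (iii). Finally, both open sets contain smooth and compactly supported data, and the segment between two such data lies in $X_M$.
\end{pr}

\end{document}
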